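\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{intro}{Theorem}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\cvb}{\overline{cv_N}}
\newcommand{\CVb}{\overline{CV_N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\size}{\mathrm{size}}

\title{The limit set and the invariant measures of $\Out(F_N)$\\ in the boundary of outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\ge 3$. We prove that $\Out(F_N)$ acts minimally on the complement of its domain of discontinuity in compactified outer space, as conjectured by Guirardel. In particular, every nonsimplicial very small $F_N$-tree is a limit of rescaled one-edge free splittings. Before projectivization, the orbit of any tree with dense orbits is dense in the cone over this limit set. We also classify the ergodic invariant Radon measures on the closure of unprojectivized outer space: they are the counting measures on orbits of free simplicial trees. Hence the boundary of outer space carries no analogue of the Thurston measure.
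\end{abstract}

\section*{Introduction}

Let $F_N$ be a free group of rank $N\ge 3$. Culler and Vogtmann's outer space $CV_N$ \cite{CV86} has a compactification $\CVb$ by projective length functions. Its points are the projective classes of minimal very small actions of $F_N$ on $\mathbb{R}$-trees. This description goes back to Cohen--Lustig \cite{CL95} and Bestvina--Feighn \cite{BF94}. Horbez \cite{Hor} completed its proof, extended it to free products, and obtained sharper approximations of trees with trivial arc stabilizers.

The space $\CVb$ is modelled on Thurston's compactification of Teichm\"uller space. Three facts describe the dynamics of a mapping class group at infinity. The action on projective measured laminations is minimal. A filling minimal lamination has a dense orbit in the unprojectivized space $\mathcal{ML}$. Finally, $\mathcal{ML}$ carries an ergodic invariant Radon measure, the Thurston measure \cite{Mas85}, and all other ergodic invariant Radon measures are built from multicurves and from Thurston measures of subsurfaces. The classification of orbit closures and of measures is due to Lindenstrauss--Mirzakhani \cite{LM08}; measures were classified independently by Hamenst\"adt \cite{Ham09}. In this paper we determine what becomes of these three facts for $\Out(F_N)$.

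The first question was studied by Guirardel \cite{Gui00}. Let $\Omega_N\subseteq\CVb$ be the set of simplicial trees with trivial edge stabilizers in whose quotient graph of groups every nontrivial vertex group is cyclic and sits at a vertex of valence one. Let $\Lambda_N$ be its complement. Guirardel showed that $\Omega_N$ is open, that $\Out(F_N)$ acts properly discontinuously on it, and that $\Lambda_N$ contains a unique minimal nonempty closed invariant set $\mathcal{M}_N$. He proved that $\mathcal{M}_N$ contains the simplicial trees in $\Lambda_N$, and the trees with dense orbits that have at most $N-1$ ergodic length measures. He conjectured that $\mathcal{M}_N=\Lambda_N$. There are trees with more ergodic measures than this, even among arational trees in large rank \cite{BFK}. We prove the conjecture.

\begin{intro}\label{thm-limit}
For all $N\ge 3$, we have $\mathcal{M}_N=\Lambda_N$. The closure of any $\Out(F_N)$-orbit in $\CVb$ is the union of this orbit and of $\Lambda_N$.
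\end{intro}

Thus $\CVb$ is the union of a domain of discontinuity and a limit set, as for a Kleinian group. Every nonempty invariant subset of $\Lambda_N$ is dense in it. For instance, a very small tree is a limit of rescaled one-edge free splittings if and only if its class is not in $\Omega_N$. This is the counterpart of the density of weighted simple closed curves in $\mathcal{ML}$. Likewise, every nonsimplicial very small tree is a projective limit of attracting trees of fully irreducible automorphisms.

We then turn to the unprojectivized space $\cvb$, from which the trivial action is excluded. No filling hypothesis is needed in the next statement, in contrast with the case of surfaces.

\begin{intro}\label{thm-orbit}
Let $N\ge 3$, and let $T\in\cvb$ be a tree with dense $F_N$-orbits. Then the closure of the $\Out(F_N)$-orbit of $T$ in $\cvb$ is the whole cone over $\Lambda_N$.
\end{intro}

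The analogy breaks down completely for measures.

\begin{intro}\label{thm-measure}
Let $N\ge 3$. Every $\Out(F_N)$-invariant Radon measure on $\cvb$ gives measure zero to the boundary $\cvb\smallsetminus cv_N$. The ergodic invariant Radon measures on $\cvb$ are exactly the positive multiples of the counting measures on orbits of trees in $cv_N$.
\end{intro}

In particular, the boundary of $CV_N$ has no conformal density in any dimension $\alpha$ for the cocycle given by translation lengths: the product of such a density with $t^{\alpha-1}dt$ would be an invariant Radon measure on the cone. The assumption $N\ge3$ is needed, since the boundary of $cv_2$ contains the measured laminations of the punctured torus, with their Thurston measure.

To prove Theorem \ref{thm-limit}, we approximate a tree by a metric graph, and look for a subgraph that can be collapsed at little cost. Guirardel finds one by keeping a single edge for each ergodic measure, whence his restriction. We do not count measures. Instead, we fold the graph and stop when a small definite proportion of its points have become recurrent at a very small scale. A variance argument then shows that the recurrent part has an edge to spare, or else is a cycle of small mass. A related link between ergodic measures and subgraphs along folding sequences appears in \cite{NPR}. Arc stabilizers are handled by a variant of the twisting construction of \cite{CL95}, which is also used in \cite{Gui00,Hor}.

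Theorem \ref{thm-measure} comes from comparing two exponential growth rates. If a proper free factor $A$ is very short in a tree, the automorphisms $x\mapsto wx$ with $w\in A$ produce exponentially many disjoint translates inside a fixed compact set. By enlarging that compact set, we make this rate exceed the growth rate of the number of markings needed to find $A$.

Section \ref{sec-back} collects the results we use. In Section \ref{sec-trivial} we prove Theorem \ref{thm-limit} for trees with trivial arc stabilizers. We finish its proof in Section \ref{sec-orbits}, where we also prove Theorem \ref{thm-orbit}. Section \ref{sec-measures}, which is independent of the previous two, is devoted to Theorem \ref{thm-measure}.

\section{Background}\label{sec-back}

\subsection{Very small trees}

We denote by $cv_N$ the space of minimal, free, simplicial metric $F_N$-trees, which we also view as marked metric graphs. We embed it in $\mathbb{R}^{F_N}$ using translation lengths $\|g\|_T$, and let $\cvb$ be its closure with the origin removed. The projectivization $\CVb$ is compact \cite{CM87}. Automorphisms act on the right, by $\|g\|_{T\varphi}=\|\varphi(g)\|_T$.

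A tree is \emph{very small} if its tripod stabilizers are trivial and its nontrivial arc stabilizers are maximal cyclic subgroups. The points of $\cvb$ are the nontrivial minimal very small trees \cite[Theorem 1]{Hor}. If $T_i\to T$, then any finite family of points $x_j\in T$ has \emph{approximations} $x_j^i\in T_i$, meaning that $d(gx^i_j,hx^i_l)\to d(gx_j,hx_l)$ for all $g,h\in F_N$ \cite{Pau89}.

Every $T\in\cvb$ has a \emph{Levitt decomposition}. This is a splitting as a graph of actions, whose edges have positive length and whose vertex trees have dense orbits; a vertex tree may be a point. Arc stabilizers in the vertex trees are trivial. See \cite{Lev94} and \cite[Theorem 4.16, Proposition 4.17]{Hor}. The sum of the lengths of the edges in the quotient is denoted by $\vol(T)$.

\begin{theo}[Horbez {\cite[Theorem 5.3]{Hor}}]\label{lip}
Let $T\in\cvb$ have trivial arc stabilizers. There are trees $S_i\in cv_N$ converging to $T$, with $\vol(S_i)\to\vol(T)$, and $1$-Lipschitz equivariant maps $S_i\to T$.
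\end{theo}

We fix a basis $x_1,\dots,x_N$ of $F_N$, and let
$$\size(T):=\min_{y\in T}\max_j d(y,x_jy).$$
By Helly's property for subtrees, this is a continuous function of the translation lengths of the elements $x_j$ and $x_jx_l^{\pm1}$. It is positive and homogeneous on $\cvb$. Hence $\{\alpha\le\size\le\beta\}$ is compact whenever $0<\alpha\le\beta$. We will also use Serre's lemma: if all elements $x_j$ and $x_jx_l$ with $j<l$ are elliptic in a tree, then $F_N$ fixes a point.

\subsection{The domain of discontinuity}

The sets $\Omega_N$ and $\Lambda_N$ were defined in the introduction.

\begin{theo}[Guirardel \cite{Gui00}]\label{gui}
Let $N\ge3$. The set $\Omega_N$ is open in $\CVb$, and $\Out(F_N)$ acts properly discontinuously on it. The set $\Lambda_N$ contains a unique minimal nonempty closed invariant subset $\mathcal{M}_N$, which is the closure of the orbit of any simplicial tree in $\Lambda_N$.
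\end{theo}

\subsection{Folding paths}\label{sec-fold}

Let $\Gamma,\Gamma'\in cv_N$ be marked metric graphs, where $\Gamma$ has no vertex of valence two. A \emph{morphism} $\pi:\Gamma\to\Gamma'$ is a map compatible with the markings which is locally isometric in the interior of every edge. After subdivision it is simplicial, so it is a composition of finitely many folds \cite{Sta83}. Performing these continuously, we get graphs $\Gamma_t$ for $t\in[0,1]$, with $\Gamma_0=\Gamma$ and $\Gamma_1=\Gamma'$, and maps $\pi_t:\Gamma\to\Gamma_t$. The map $\pi_{t'}$ factors through $\pi_t$ when $t\le t'$.

The graph $\Gamma_t$ may have points of valence one, all of which are images of vertices of $\Gamma$. Its \emph{core} is the union of its immersed loops, and varies continuously in $cv_N$. As vertices of $\Gamma_t$, we take the images of the vertices of $\Gamma$ and the points of valence at least three. Every edge of $\Gamma$ then maps to a reduced edge path, and $\Gamma_t$ has at most
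$$E:=7N$$
edges.

\section{Nonsimplicial trees with trivial arc stabilizers are in the minimal set}\label{sec-trivial}

This section contains the main step in the proof of Theorem \ref{thm-limit}.

\begin{prop}\label{main-step}
Let $T\in\cvb$ be nonsimplicial, with trivial arc stabilizers. Then $[T]\in\mathcal{M}_N$.
\end{prop}

Some vertex tree in the Levitt decomposition of $T$ is nondegenerate. Its stabilizer is finitely generated and fixes no point, so it contains a hyperbolic element $p_0$. Let $P\subseteq F_N\smallsetminus\{1\}$ be a finite set containing $p_0$. For a tree or a marked graph $X$, we let $L(X):=(\|p\|_X)_{p\in P}\in\mathbb{R}^P$. We write $|\cdot|_1$ and $|\cdot|_2$ for the usual norms on $\mathbb{R}^P$. We rescale $T$ so that $|L(T)|_1=1$, and let $m_0:=\|p_0\|_T$.

Fix $\eta$ with $0<\eta<m_0/(20E)$. By Theorem \ref{gui}, it suffices to find a simplicial tree $U$ such that
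\begin{equation}\label{goal}
[U]\in\Lambda_N\quad\text{and}\quad |L(U)-L(T)|_1\le 20E\eta .
\end{equation}
We set
$$C:=\frac{12}{\eta},\qquad \eta_1:=\frac{\eta}{4EN},\qquad \kappa:=\frac{\eta_1}{2E^2C}.$$
The number $\delta>0$ below is assumed to be sufficiently small in terms of $N$, $|P|$ and $\eta$.

\subsection{A morphism with small variance}

Given an edge $e$ of a marked graph $\Gamma$, let $\ell_e$ be its length. Let $v_e\in\mathbb{N}^P$ record the number of times that the immersed loop representing each $p\in P$ crosses $e$. Thus $L(\Gamma)=\sum_e\ell_ev_e$. We let $w_e:=|v_e|_1$ and $\theta_e:=v_e/w_e$, with $\theta_e:=0$ if $w_e=0$. Let $\mu$ be the measure on $\Gamma$ with density $w_e$ on $e$.

Now let $\pi:\Gamma\to\Gamma'$ be a morphism, with folding path $(\Gamma_t)$. For an edge $f$ of $\Gamma_t$, let $n_t(e,f)$ be the number of times $\pi_t(e)$ crosses $f$. Set
$$\tilde v_f:=\sum_e n_t(e,f)\,v_e,\qquad \tilde\theta_f:=\tilde v_f/|\tilde v_f|_1 ,$$
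again with $\tilde\theta_f:=0$ if $\tilde v_f=0$. The \emph{mass} of $f$ is $\mu(\pi_t^{-1}(f))=\ell_f|\tilde v_f|_1$. The vector $\tilde v_f$ counts crossings before tightening. So $v_f\le\tilde v_f$ in each coordinate, and
\begin{equation}\label{tighten}
\sum_f\ell_f|\tilde v_f-v_f|_1=|L(\Gamma)-L(\Gamma_t)|_1\le |L(\Gamma)-L(\Gamma')|_1 .
\end{equation}
The \emph{variance} at time $t$ is
$$D_t:=\sum_{e,f}\ell_f\,n_t(e,f)\,w_e\,|\theta_e-\tilde\theta_f|_2^2 .$$
This is the squared distance in $L^2(\mu)$ from $\theta$ to the space of functions that factor through $\pi_t$. Therefore $D_t\le D_1$.

\begin{lemma}\label{choice}
There are a morphism $\pi:\Gamma\to\Gamma'$ and a number $r>0$ such that
\begin{enumerate}
\item $|L(\Gamma)-L(T)|_1\le\delta$ and $|L(\Gamma)-L(\Gamma')|_1\le\delta$,
\item $r\sum_e w_e\le\delta$, the sum being over the edges of $\Gamma$,
\item some closed set $Y\subseteq\Gamma'$ of length at most $\delta r$ satisfies $\mu(\pi^{-1}(Y))\ge m_0$,
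\item $D_1\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_i:S_i\to T$ be given by Theorem \ref{lip}. For $v\in\mathbb{R}_+^P$, let $\psi(v):=|v|_2^2/|v|_1$, with $\psi(0):=0$. This function is $2$-Lipschitz for $|\cdot|_1$. For a marked graph $X$, let $\Psi(X):=\sum_e\ell_e\psi(v_e)\le|L(X)|_1$. After passing to a subsequence, we can assume that $\Psi(S_i)$ converges.

Fix a large index $i$. Choose $r$ so that the second property holds for $S_i/F_N$, and then take $j$ very large in terms of $i$ and $r$. Send representatives of the orbits of vertices of $S_i$ to approximations in $S_j$ of their $g_i$-images. Extend this equivariantly, sending edges to geodesics. The image of an edge $e$ has length at most $\ell_e+o(1)$ as $j\to\infty$.

Let $\Gamma$ be the graph $S_i/F_N$ with these new lengths. Edges of length zero form a forest, because $S_j$ is free, and we collapse them. This does not alter $v_e$ for the other edges. We get a morphism $\pi$ from $\Gamma$ to $\Gamma':=S_j/F_N$. We have $L(S_j)\le L(\Gamma)\le L(S_i)+o(1)$ in each coordinate, which gives the first property.

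Expanding the squares in the definition of $D_1$, and using \eqref{tighten}, we find
$$D_1=\Psi(\Gamma)-\sum_f\ell_f\psi(\tilde v_f)\le\Psi(S_i)+o(1)-\Psi(S_j)+2|L(\Gamma)-L(\Gamma')|_1 .$$
This gives the fourth property when $i$ is large enough.

Let $Y$ be the image in $\Gamma'$ of the set of points that $g_j$ sends into vertex trees of the Levitt decomposition of $T$. The map $g_j$ is onto and $1$-Lipschitz, so the complement of $Y$ has length at least $\vol(T)$. Hence $Y$ has length at most $\vol(S_j)-\vol(T)$, which tends to zero. The axis of $p_0$ in $T$ lies in a vertex tree, and is covered by the image of the axis of $p_0$ in $S_j$. So the loop representing $p_0$ in $\Gamma'$ spends length at least $m_0$ in $Y$. This proves the third property.
\end{proof}

From now on, $\pi$ and $r$ are fixed as in Lemma \ref{choice}.

\subsection{Returns}

We orient every edge $e$ of $\Gamma$ and identify it with an interval. An interior point $x\in e$ \emph{returns at $x'$ at time $t$} if $x'>x$ is an interior point of $e$, and $\pi_t(x+s)=\pi_t(x'+s)$ for all $s$ close to zero. Then $\pi_t([x,x'])$ is an immersed loop, the \emph{return loop}. We say that $x$ \emph{returns within} $\rho$ if this happens for some $x'\le x+\rho$. The following is a form of Kac's lemma.

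\begin{lemma}\label{kac}
Let $0<\rho\le Cr$, and let $X\subseteq\Gamma_t$ be a measurable set of length $\lambda$. The points of $\pi_t^{-1}(X)$ that do not return within $\rho$ at time $t$ have total $\mu$-measure at most $6\lambda/\rho$.
\end{lemma}

\begin{proof}
Fix a point of $X$ which is not a vertex, and one of the two directions at this point. Its non-returning preimages in $e$ with this direction are more than $\rho$ apart, so there are at most $\ell_e/\rho+1$ of them. The measure in question is thus at most $2\lambda(\mu(\Gamma)/\rho+\sum_ew_e)$. We conclude since $\mu(\Gamma)\le2$ and $\rho\sum_ew_e\le C\delta\le1$.
\end{proof}

Let $R_t$ be the set of points that return within $r$ at time $t$. It increases with $t$. Its measure is continuous in $t$, because a fold over a short time identifies two short segments, whose preimage in $\Gamma$ has small measure. We have $R_0=\emptyset$. Lemma \ref{kac}, applied to $Y$, gives $\mu(R_1)\ge m_0-6\delta>\eta$. We can therefore choose $t_1$ such that
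$$\mu(R_{t_1})=\eta .$$

Let $t\le t_1$. An edge $f$ of $\Gamma_t$ is \emph{short} if $\ell_f\le\eta r$, and \emph{long} otherwise. It is \emph{frequent} for an edge $e$ of $\Gamma$ if $r\,n_t(e,f)\,w_e\ge\kappa$. Let $Z_e(t)$ be the union of the edges that are frequent for $e$.

\begin{lemma}\label{properties}
For all $t\le t_1$, the following hold.
\begin{enumerate}
\item The short edges of $\Gamma_t$ have total mass at most $7E\eta$.
\item If $f$ is long, and frequent for $e$, then $f$ has mass at least $\kappa\eta$, and $|\theta_e-\tilde\theta_f|_2^2\le\delta/(\kappa\eta)$.
\item There is a set $B_t\subseteq\Gamma$ with $\mu(B_t)\le\eta_1/2$ such that, if $x\in e\smallsetminus B_t$ returns at some $x'\le x+Cr$ at time $t$, then the return loop lies in $Z_e(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The short edges have total length at most $E\eta r$. By Lemma \ref{kac}, their mass is at most $\mu(R_t)+6E\eta\le7E\eta$.

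If $f$ is long and frequent for $e$, then $\ell_fn_t(e,f)w_e\ge\kappa\eta$. The second assertion follows, since $D_t\le\delta$.

Let $B_t$ consist of the points $x$, in any edge $e$, such that $[x,x+Cr]\cap e$ contains a preimage of the midpoint of an edge that is not frequent for $e$. Each pair $(e,f)$ contributes at most $w_en_t(e,f)Cr\le C\kappa$ to $\mu(B_t)$. So $\mu(B_t)\le E^2C\kappa=\eta_1/2$. An immersed loop passes through the midpoint of every edge whose interior it meets, and the third assertion follows.
\end{proof}

\subsection{Subgraphs that can be collapsed}

A connected subgraph $Z\subseteq\Gamma_t$, of rank at least two and with no vertex of valence one, is \emph{homogeneous} if there are edges $e,e'$ of $\Gamma$ with the following properties. Every long edge of $Z$ is frequent for $e$ or for $e'$; and if $e\neq e'$, then some long edge is frequent for both.

An embedded cycle $c\subseteq\Gamma_t$ is \emph{terminal} if exactly one half-edge of the core of $\Gamma_t$ starts on $c$ without being contained in $c$.

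\begin{lemma}\label{collapse}
Assume that for some $t\le t_1$, the graph $\Gamma_t$ contains either a homogeneous subgraph, or a non-terminal embedded cycle of mass at most $9E\eta$. Then some simplicial tree $U$ satisfies \eqref{goal}.
\end{lemma}

\begin{proof}
In all cases $U$ is obtained from the core of $\Gamma_t$ by collapsing a proper subgraph, and possibly changing the length of one edge. So $U$ has trivial edge stabilizers, and belongs to $\cvb$. Recall that $|L(\Gamma_t)-L(T)|_1\le2\delta$.

Collapsing a non-terminal cycle creates a vertex of valence at least two with nontrivial group, so $[U]\in\Lambda_N$. It changes $L$ by at most the mass of the cycle.

Let $Z$ be homogeneous. If all its edges are short, we collapse it. This creates a noncyclic vertex group, and changes $L$ by at most $7E\eta$.

Otherwise, let $f_0$ be a long edge of $Z$, and let $m\le2$ be the total mass of the long edges of $Z$. We collapse all the edges of $Z$ except $f_0$, and give $f_0$ the length $\ell':=m/|\tilde v_{f_0}|_1$. Then
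$$L(U)-L(\Gamma_t)=\ell'v_{f_0}-\sum_{f\subseteq Z}\ell_fv_f .$$
The short edges contribute at most $7E\eta$ to this vector. By Lemma \ref{properties}, we have $\ell'/\ell_{f_0}\le2/(\kappa\eta)$. By \eqref{tighten}, replacing $v$ by $\tilde v$ in the remaining terms therefore introduces an error of at most $\delta+2\delta/(\kappa\eta)$. These terms then become
$$\sum_{f\subseteq Z\text{ long}}\ell_f|\tilde v_f|_1\,(\tilde\theta_{f_0}-\tilde\theta_f).$$
By Lemma \ref{properties} and homogeneity, $|\tilde\theta_{f_0}-\tilde\theta_f|_2\le4\sqrt{\delta/(\kappa\eta)}$ for each such $f$. The estimate in \eqref{goal} follows, as $\delta$ is small.

It remains to check that $[U]\in\Lambda_N$. If $f_0$ does not separate $Z$, it becomes a loop at a vertex with nontrivial group, and we are done. If $f_0$ separates $Z$, both sides contain a cycle, so both endpoints of $f_0$ acquire nontrivial groups. Were they both cyclic and of valence one, we would have $N=2$.
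\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{main-step}]
We assume that the hypothesis of Lemma \ref{collapse} fails, and seek a contradiction. In particular, for all $t\le t_1$ and all $e$, every component of $Z_e(t)$ has rank at most one. So $Z_e(t)$ contains at most $N$ embedded cycles, and every immersed loop in $Z_e(t)$ is a power of one of them.

\medskip
\noindent\textit{Step 1: A cycle carrying many returns.}
The set $R_{t_1}\smallsetminus B_{t_1}$ has measure at least $\eta/2$. Hence there is an embedded cycle $c\subseteq\Gamma_{t_1}$, of length $\ell\le r$, which is a return loop for a set of points of measure at least $\eta/(2EN)=2\eta_1$. Let $a\in F_N$ be represented by $c$. It is primitive.

Let $Q_t$ be the set of all points $x\in\Gamma$ that return at $x+\ell$ at time $t$, with return loop representing the conjugacy class of $a^{\pm1}$. As for $R_t$, the measure of $Q_t$ is continuous and nondecreasing, and vanishes at $t=0$. Choose $t_0<t_1$ such that
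\begin{equation}\label{increase}
\mu(Q_{t_0})=\eta_1,\qquad\text{while}\qquad\mu(Q_{t_1})\ge2\eta_1 .
\end{equation}
For $t\in[t_0,t_1]$, let $c_t$ be the immersed loop representing $a$ in $\Gamma_t$. The set $Q_t\smallsetminus B_t$ is nonempty. So $c_t$ has length $\ell$ and lies in $Z_e(t)$ for some $e$. Since $a$ is not a proper power, $c_t$ is embedded.

\medskip
\noindent\textit{Step 2: For all $t\in[t_0,t_1]$, the cycle $c_t$ has mass at most $9E\eta$.}
Assume otherwise. Remove from $\pi_t^{-1}(c_t)$ the preimages of the short edges and the set $R_t$. What is left has measure greater than $\eta$. By Lemma \ref{kac}, the points of $\pi_t^{-1}(c_t)$ that do not return within $Cr$ have measure at most $6/C=\eta/2$.

So there is a point $x\notin B_t$, in some edge $e'$, which lies over a long edge $f\subseteq c_t$ and returns within $Cr$ but not within $r$. Its return loop $\gamma$ contains $f$ and lies in $Z_{e'}(t)$. It is not contained in $c_t$, since otherwise $x$ would return at $x+\ell$. Hence $c_t\cup\gamma$ has rank at least two. The edge $f$ is frequent for both $e$ and $e'$, so $c_t\cup\gamma$ is homogeneous. This contradicts our assumption.

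\medskip
\noindent\textit{Step 3: Terminal cycles do not gain returns.}
By Step 2 and our assumption, $c_t$ is terminal for all $t\in[t_0,t_1]$. The edge joining $c_t$ to the rest of the core defines a free splitting $F_N=A\ast\langle a\rangle$. Having an edge dual to a given free splitting is an open condition in $cv_N$. So this splitting is locally constant in $t$, hence constant on $[t_0,t_1]$.

Call a \emph{window} a subpath of length $\ell$ that goes once around $c_t$. We measure a set of windows by the length of the set of their initial points. Let $\omega$ be the total measure of the windows in the immersed loops representing the elements of $P$ in $\Gamma_t$. Each syllable $a^n$ in the cyclically reduced form of $p\in P$ in $A\ast\langle a\rangle$ contributes $(|n|-1)\ell$. The exception is when $p$ is conjugate to $a^n$, in which case it contributes $|n|\ell$. So $\omega$ does not depend on $t$.

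The loops representing $P$ in $\Gamma$ consist of $\sum_ew_e$ edges in total. The number $\mu(Q_t)$ is the total measure of the windows contained in the images of these edges. Tightening the loops in $\Gamma_t$ removes an initial and a terminal segment from each of these images, of total length at most $\delta$. This destroys windows of measure at most $\delta$. Windows of the tightened loops that are not contained in the image of a single edge have measure at most $\ell\sum_ew_e\le\delta$. Hence $|\mu(Q_t)-\omega|\le\delta$ for all $t\in[t_0,t_1]$. This contradicts \eqref{increase} as soon as $2\delta<\eta_1$.
\end{proof}

\section{Orbit closures}\label{sec-orbits}

\subsection{Creating arc stabilizers by twisting}

Let $U\in\cvb$. We call an edge of its Levitt decomposition \emph{cyclic} if its stabilizer is nontrivial. Let $\overline{U}$ be the tree obtained by giving length zero to all cyclic edges. It is minimal, and may be a point. It has trivial arc stabilizers. Indeed, an element fixing two points of $\overline{U}$ fixes the segment between their preimages in $U$, and this segment is not contained in the union of the cyclic edges.

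\begin{lemma}\label{twist}
Let $T_i\in\cvb$ be trees with trivial arc stabilizers, whose length functions converge to that of $\overline{U}$. Assume that the generators of the stabilizers of the cyclic edges of $U$ are hyperbolic in every $T_i$. Then there are automorphisms $\varphi_i$ such that $T_i\varphi_i\to U$.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of a cyclic edge. Its fixed set in $U$ contains no tripod, and $H$ is its own normalizer. We can therefore choose, equivariantly, a generator of each such $H$ and an orientation of its fixed set. This gives each cyclic edge $e$ an orientation and a generator $c_e$ of its stabilizer. Since $0<\|c_e\|_{T_i}\to0$, there are positive integers $k_i(e)$, constant on orbits, such that $k_i(e)\|c_e\|_{T_i}$ converges to the length of $e$.

Fix a point $x\in U$ in a vertex tree. Let $g\in F_N$, and let $e_1,\dots,e_m$ be the cyclic edges crossed by $[x,gx]$, in order. Set $u_j:=c_{e_j}^{\pm k_i(e_j)}$, the sign being that of the crossing. The formula
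$$\varphi_i(g):=u_1\cdots u_m\,g$$
defines an automorphism, namely a product of Dehn twists along the orbits of cyclic edges. We will show that $d(y_0,\varphi_i(g)y_0)\to d_U(x,gx)$, where $y_0\in T_i$ approximates the image of $x$ in $\overline{U}$. This implies that $T_i\varphi_i\to U$.

Let $y_1,\dots,y_m\in T_i$ approximate the images of $e_1,\dots,e_m$ in $\overline{U}$, and let $y_{m+1}:=gy_0$. If $\overline{U}$ is a point, we take $y_0=\dots=y_m$ to be a point realizing $\size(T_i)$. Write $z_j:=u_1\cdots u_j$. The point $y_0$ is joined to $\varphi_i(g)y_0$ by a path which alternates between the \emph{straight} pieces $z_j[y_j,y_{j+1}]$ and the \emph{twisted} pieces $z_{j-1}[y_j,u_jy_j]$. The distance from $y_j$ to the axis of $c_{e_j}$ tends to zero. So the length of the $j$-th twisted piece converges to that of $e_j$, and the length of the whole path converges to $d_U(x,gx)$.

Discard the straight pieces whose length tends to zero. It is enough to show that the overlap between any two consecutive remaining pieces tends to zero.

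A twisted piece cannot have a definite overlap with an adjacent straight piece, for then $c_{e_j}$ would fix a nondegenerate arc in $\overline{U}$.

Consider two consecutive twisted pieces. Up to a translation and to errors tending to zero, they lie on the axes of $c_{e_j}$ and $c_{e_{j+1}}$. If these elements do not commute, their axes overlap in length at most the sum of their translation lengths, because $T_i$ has trivial arc stabilizers. This sum tends to zero. If they commute, then $e_j$ and $e_{j+1}$ have the same stabilizer and the same generator, and are crossed with the same sign. The two pieces then follow their common axis in the same direction.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-limit} and \ref{thm-orbit}}

\begin{proof}[Proof of Theorem \ref{thm-limit}]
Let $[U]\in\Lambda_N$. By Theorem \ref{gui}, we can assume that $U$ is nonsimplicial. Then $\overline{U}$ is nonsimplicial, and $[\overline{U}]\in\mathcal{M}_N$ by Proposition \ref{main-step}.

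As $N\ge3$, there is a free nonsimplicial tree $T_+\in\cvb$, for instance the attracting tree of an atoroidal fully irreducible automorphism. Its class lies in $\mathcal{M}_N$ by Proposition \ref{main-step}, so its orbit is dense in $\mathcal{M}_N$. Hence $\overline{U}$ is a limit of free trees $T_i$ with $[T_i]\in\mathcal{M}_N$. Lemma \ref{twist} gives $[U]\in\mathcal{M}_N$. Thus $\mathcal{M}_N=\Lambda_N$.

The closure of any orbit is compact. By proper discontinuity on $\Omega_N$, it meets $\Lambda_N$, and its points outside the orbit lie in $\Lambda_N$. By minimality it contains $\Lambda_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-orbit}]
Let $X$ be the closure of the orbit of $T$. It is contained in the cone over the closed set $\Lambda_N$.

The tree $T$ has trivial arc stabilizers and volume zero. Let $S_i\to T$ be given by Theorem \ref{lip}. A maximal subtree of $S_i/F_N$ provides a basis of $F_N$ whose elements move some point of $T$ by at most $2\vol(S_i)$. So there are trees $T_i$ in the orbit of $T$ with $\size(T_i)\to0$. By Serre's lemma, one of the primitive elements $x_j$ or $x_jx_l$ is hyperbolic in $T_i$. After applying one of finitely many automorphisms, we can assume that $x_1$ is hyperbolic in every $T_i$.

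Let $U$ be the Bass--Serre tree of the HNN extension with vertex group
$$\langle x_1,\dots,x_{N-1},x_Nx_1x_N^{-1}\rangle,$$
edge group $\langle x_1\rangle$ and stable letter $x_N$. It is very small, and $\overline{U}$ is a point. By Lemma \ref{twist}, we have $\lambda U\in X$ for every $\lambda>0$. As $X$ is closed and invariant, it contains the cone over the closure of the orbit of $[U]$. This closure is $\Lambda_N$ by Theorem \ref{thm-limit}.
\end{proof}

\section{Invariant Radon measures}\label{sec-measures}

Throughout this section, $m$ is an $\Out(F_N)$-invariant Borel measure on $\cvb$ which is finite on compact sets. If a finitely generated subgroup $A$ is not elliptic in $T$, we denote by $T_A$ its minimal subtree. It is the union of the axes of the hyperbolic elements of $A$.

\subsection{Trees in which a free factor grows fast}

The following estimate is the source of all null sets below.

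\begin{prop}\label{inequality}
For all $\beta,R>0$, there is a compact set $K\subseteq\cvb$ with the following property. Let $b_1,\dots,b_N$ be a basis of $F_N$, let $2\le s<N$, and let $A:=\langle b_1,\dots,b_s\rangle$. Let $M\ge1$ be an integer. Consider the trees $T\in\cvb$ in which $A$ is not elliptic, and which contain a point $y$ such that
\begin{itemize}
\item $d(y,b_jy)\le\beta$ for all $j\le N$, and
\item $T_A$ contains at least $M$ points at distance exactly $R$ from $y$.
\end{itemize}
These trees are contained in a Borel set of measure at most $m(K)/M$.
\end{prop}

For $y\in T$, we let $\Delta(y):=\max_{j\le s}d(y,b_jy)$.

\begin{lemma}\label{center}
If $\Delta(y)\le\lambda$ and $\Delta(z)\le\lambda$, then $d(y,z)\le20\lambda$.
\end{lemma}

\begin{proof}
Assume that $d(y,z)>20\lambda$. On the part of $[y,z]$ at distance more than $\lambda$ from the endpoints, each of $b_1^{\pm1},b_2^{\pm1}$ acts as a translation along $[y,z]$, of length at most $\lambda$. Hence $[b_1,b_2]$ and $b_1[b_1,b_2]b_1^{-1}$ both fix a nondegenerate arc around the midpoint. They do not commute, so this contradicts the fact that arc stabilizers are cyclic.
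\end{proof}

\begin{proof}[Proof of Proposition \ref{inequality}]
By invariance of $m$, we can assume that $b_j=x_j$ for all $j$. For $u\in A$, let
$$\rho_T(u):=\inf_{z\in T}\max\{\Delta(z),d(z,uz)\}.$$
This is a Borel function of $T$, and only involves the action of $A$. If $\Delta(y)\le\beta$, then Lemma \ref{center} gives
\begin{equation}\label{rho}
\rho_T(u)\le\max\{\beta,d(y,uy)\}\qquad\text{and}\qquad d(y,uy)\le41\max\{\beta,\rho_T(u)\}.
\end{equation}
Let $R':=R+2001\beta$. A \emph{list} for $T$ is a subset $W\subseteq A$ of cardinality $M$ such that
$$42\beta<\rho_T(w)\le R'\quad\text{and}\quad\rho_T(w^{-1}w')>42\beta\qquad\text{for all distinct }w,w'\in W.$$
Let $X$ be the Borel set of all trees of size at most $\beta$ that admit a list.

Every tree $T$ as in the statement belongs to $X$. Indeed, from each of the $M$ given points, move a distance $2000\beta$ inside $T_A$, away from $y$. The points we reach are at least $4000\beta$ apart. The $A$-translates of the segments $[y,b_jy]$ with $j\le s$ cover $T_A$, so each of these points is within $\beta$ of a point $wy$ with $w\in A$. By \eqref{rho}, these elements $w$ form a list.

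Enumerate the subsets of $A$ of cardinality $M$. For $T\in X$, let $W(T)$ be the first one which is a list for $T$. It only depends on the function $\rho_T$. Let $X_w:=\{T\in X\mid w\in W(T)\}$, so that
$$\sum_{w\in A}m(X_w)=M\,m(X).$$
Let $\tau_w$ be the automorphism that sends $x_N$ to $wx_N$ and fixes the other basis elements. It suffices to prove that the sets $X_w\tau_w$ are pairwise disjoint, and contained in
$$K:=\{\beta\le\size\le42R'\}.$$

Let $T\in X_w$, and let $y\in T$ realize the size of $T$. The tree $T\tau_w$ has the same underlying $A$-tree as $T$, and in $T\tau_w$ the point $x_Ny$ lies within $\beta$ of $wy$. By \eqref{rho}, the size of $T\tau_w$ is at most $41R'+\beta\le42R'$. Suppose it were at most $\beta$, and realized at $z$. Then $d(y,z)\le20\beta$, so $d(y,wy)\le42\beta$. This contradicts $\rho_T(w)>42\beta$. Hence $T\tau_w\in K$.

Assume now that $T\tau_w=T'\tau_{w'}$ with $T'\in X_{w'}$, and let $y'$ realize the size of $T'$. We identify the underlying $A$-trees. Then $\rho_T=\rho_{T'}$, so $w$ and $w'$ belong to the same list. By Lemma \ref{center}, we have $d(y,y')\le20\beta$. In the tree $T\tau_w$, the point $x_Ny$ is within $\beta$ of $wy$, and $x_Ny'$ is within $\beta$ of $w'y'$. So $d(wy,w'y)\le42\beta$, and \eqref{rho} forces $w=w'$.
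\end{proof}

\subsection{Almost every tree in the boundary is arational}

A tree in $\cvb\smallsetminus cv_N$ is \emph{arational} if every nontrivial proper free factor acts freely and simplicially on its minimal subtree. Arational trees have dense orbits; see \cite{Rey} or \cite[Section 2.2]{BGH}.

\begin{prop}\label{nonarational}
The trees in $\cvb\smallsetminus cv_N$ that are not arational are contained in a set of measure zero.
\end{prop}

\begin{proof}
Let $T$ be such a tree. We first find a proper free factor $A$, of rank at least two, which is not elliptic and whose action on $T_A$ is not free and simplicial. If no primitive element is elliptic, this follows from the definition. Otherwise, let $b_1,\dots,b_N$ be a basis with $b_1$ elliptic. By Serre's lemma, one of the free factors $\langle b_1,b_j\rangle$ or $\langle b_1,b_jb_l\rangle$, with $1<j<l$ in the latter case, is not elliptic. It is proper because $N\ge3$, and we take it for $A$.

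Let $y\in T$. We claim that some sphere centered at $y$ has infinite intersection with $T_A$. Otherwise $T_A$, which has no leaves, is a locally finite simplicial tree. It is not a line, because $A$ is nonabelian and arc stabilizers are cyclic. The stabilizer of a branch point virtually fixes a tripod, so it is trivial. Hence the action on $T_A$ is free, a contradiction.

All larger spheres then also have infinite intersection with $T_A$. So $T$ satisfies the hypotheses of Proposition \ref{inequality} for all $M$, with a fixed choice of a basis, of $s$, and of integers $\beta$ and $R$. There are countably many such choices, and each of them gives a null set.
\end{proof}

\subsection{Counting markings}

Let $Z$ be a connected metric graph of rank two with no vertex of valence one, and let $\sys(Z)$ be the length of its shortest cycle. We set
$$h(Z):=\frac{1}{\vol(Z)}\log\left(1+\frac{\vol(Z)}{\sys(Z)}\right).$$
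This quantity serves as a substitute for the volume entropy. It is a decreasing function of both $\vol(Z)$ and $\sys(Z)$, and satisfies $h(Z)\ge\log2/\vol(Z)$. For $\Gamma\in cv_N$, let $h(\Gamma)$ be the maximum of $h(Z)$ over all such subgraphs $Z\subseteq\Gamma$.

\begin{lemma}\label{count}
For every $\beta>0$ there is $C_0>0$ such that the following holds for all integers $k\ge1$. The graphs $\Gamma\in cv_N$ with
$$\vol(\Gamma)\le1,\qquad\size(\Gamma)\le\beta,\qquad h(\Gamma)\le k$$
have at most $e^{C_0k}$ distinct underlying marked graphs.
\end{lemma}

\begin{proof}
The implied constants in this proof only depend on $N$ and $\beta$. We give $\Gamma$ its natural edges, of which there are fewer than $3N$. The marking is determined by $N$ reduced edge loops based at a vertex, each of length at most $\beta+2$. It suffices to bound the number of possibilities for one such loop $\gamma$.

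Call an edge \emph{small} if its length is less than $1/(30Nk)$. The small edges have total length less than $1/(10k)$. As $h(\Gamma)\le k$, each component of their union has rank at most one. There are boundedly many choices for the graph and for its set of small edges.

The loop $\gamma$ crosses $O(k)$ edges that are not small, and there are $e^{O(k)}$ possibilities for the sequence of these edges. Each of the $O(k)$ maximal subpaths made of small edges is then determined, up to two choices, by the number $q\ge0$ of complete turns it makes around the cycle of its component. We claim that
\begin{equation}\label{product}
\prod(1+q)\le e^{O(k)},
\end{equation}
the product being taken over these subpaths. This implies the lemma, because the number of sequences $(q_1,\dots,q_n)$ with $\prod(1+q_i)\le B$ is at most $B^2\big(\sum_{q\ge0}(1+q)^{-2}\big)^n$.

Let $\gamma_1,\dots,\gamma_n$ be the subpaths with $q\ge1$, in order. Let $\ell_i$ be the length of $\gamma_i$. Let $c_i$ be the cycle around which it turns $q_i$ times, and $\sigma_i$ the length of $c_i$. For $i<n$, consider the part of $\gamma$ from the last point of $\gamma_i$ on $c_i$ to the first point of $\gamma_{i+1}$ on $c_{i+1}$, and let $d_i$ be its length. This reduced path leaves $c_i$, so together with $c_i$ and $c_{i+1}$ it spans a connected graph of rank at least two. Hence $c_i$ lies in a subgraph $Z$ of rank two as above, of volume $V\le d_i+1/k$. The same is true for $i=n$ if we set $d_n:=1$.

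The inequality $h(Z)\le k$ gives $V/\sigma_i\le e^{kV}$ and $V\ge\log2/k$. Therefore $1/\sigma_i\le6k\,e^{kd_i}$, and
$$1+q_i\le1+\frac{\ell_i}{\sigma_i}\le6\,e^{k(\ell_i+d_i)}.$$
Since $n=O(k)$ and $\sum_i(\ell_i+d_i)\le2\beta+5$, we obtain \eqref{product}.
\end{proof}

\subsection{Arational trees form a null set}

\begin{lemma}\label{growth}
Let $A$ be a free group of rank two acting freely and simplicially on $T_A\subseteq T$. Assume that $Z':=T_A/A$ has volume at most $1/2$, and let $y\in T$ be within $1/2$ of $T_A$. For all $R\ge8$, the tree $T_A$ contains at least $e^{Rh(Z')/16}$ points at distance $R$ from $y$.
\end{lemma}

\begin{proof}
Write $V:=\vol(Z')$ and $\sigma:=\sys(Z')$. Choose a branch point of $Z'$ on a shortest cycle, and a lift $y'\in T_A$ of this point with $d(y,y')\le1$. There are noncommuting elements $a,b\in A$ with $d(y',ay')=\sigma$ and $d(y',by')\le2V$. Let
$$J:=\lfloor V/\sigma\rfloor+1\ge\sqrt{1+V/\sigma},\qquad n:=\left\lfloor\frac{R-2}{4V}\right\rfloor\ge\frac{R}{8V}.$$
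The $J^n$ elements $a^{j_1}b\cdots a^{j_n}b$ with $1\le j_i\le J$ are distinct, and move $y'$ by at most $4Vn\le R-2$. So $T_A$ has at least $J^n\ge e^{Rh(Z')/16}$ branch points at distance less than $R$ from $y$. As $T_A$ has no leaves, it has at least as many points at distance $R$ from $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-measure}]
By Proposition \ref{nonarational}, the first assertion reduces to showing that for each $\beta>0$, the arational trees of size less than $\beta$ are contained in a null set. Let $C_0$ be given by Lemma \ref{count}. Fix $R\ge8$ with $R>32C_0$. Let $K$ be the compact set provided by Proposition \ref{inequality} for the parameters $1$ and $R$.

To each marked graph $\Gamma$ and each connected rank two subgraph $Z$ with no vertex of valence one, we associate a basis of $F_N$. We obtain it from a base vertex in $Z$ and a maximal subtree of $\Gamma$ extending a maximal subtree of $Z$. We order it so that its first two elements generate $A:=\pi_1(Z)$. Let $\mathcal{B}_k$ be the set of bases obtained from the marked graphs counted in Lemma \ref{count}. It has at most $C_1e^{C_0k}$ elements, where $C_1$ only depends on $N$.

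Let $T$ be arational, with $\size(T)<\beta$. It has dense orbits, so Theorem \ref{lip} gives trees $S_i\to T$ with $\vol(S_i)\to0$. For $i$ large, the graph $\Gamma:=S_i/F_N$ has volume at most $1/2$ and size at most $\beta$. Moreover $k:=\lceil h(\Gamma)\rceil$ tends to infinity with $i$, and $k\le2h(\Gamma)$.

Choose $Z\subseteq\Gamma$ with $h(Z)=h(\Gamma)$. The corresponding basis belongs to $\mathcal{B}_k$. Its elements move a lift of the base vertex by at most $1$, so they move the image $y\in T$ of this lift by at most $1$. As $T$ is arational, $A$ acts freely and simplicially on $T_A$, and $y$ is within $1/2$ of $T_A$.

The image in $T$ of the minimal subtree of $A$ in $S_i$ contains $T_A$. Since the map $S_i\to T$ is $1$-Lipschitz, the volume and the systole of $T_A/A$ are at most those of $Z$. Hence $h(T_A/A)\ge h(Z)\ge k/2$. By Lemma \ref{growth}, the tree $T_A$ contains at least $e^{Rk/32}$ points at distance $R$ from $y$.

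Apply Proposition \ref{inequality}, with $s=2$, to every basis in $\mathcal{B}_k$. We get a Borel set $X_k$, independent of $T$, such that $T\in X_k$ and
$$m(X_k)\le C_1\,e^{(C_0-R/32)k}\,m(K).$$
These bounds are summable. Every arational tree of size less than $\beta$ belongs to $X_k$ for infinitely many $k$, so the Borel--Cantelli lemma proves the first assertion.

An ergodic invariant Radon measure is therefore carried by $cv_N$. The action on $cv_N$ is properly discontinuous, so the measure is carried by a single orbit, and is a multiple of the counting measure on it. Conversely, a finite metric graph has only finitely many markings of bounded size. So the counting measure on any orbit in $cv_N$ is finite on compact subsets of $\cvb$.
\end{proof}

\end{document}
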